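\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small,md,sc]{titlesec}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\SHs}{\mathsf{SH}^{S^1}}
\newcommand{\ozpi}{[\tfrac{1}{p}]}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoNo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
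\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\title{The Friedlander--Voevodsky vanishing theorem without transfers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Main results}

Assuming resolution of singularities, Friedlander and Voevodsky showed that a presheaf with transfers whose cdh sheafification is zero has a locally acyclic Suslin complex (\cite[Theorem 5.5]{FV}, \cite[Theorem 4.1.2]{Voe00}). Kelly proved this unconditionally over a perfect field, after inverting the exponential characteristic \cite[Theorem 5.3.1]{Kel}. In this article we show that the transfers are not needed.

Call a presheaf on $Sm(S)$ \emph{motivically trivial} if it becomes zero in the $S^1$-stable motivic homotopy category $\SHs(S)$. For a presheaf with transfers $F$ over a perfect field, this means exactly that $\underline{C}_*(F)_{Nis}$ is acyclic. So the following statement contains Kelly's theorem.

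\begin{theoNo}[{Theorem~\ref{theo:field}, cf. \cite[Theorem 5.3.1]{Kel}}]
Let $k$ be a perfect field of exponential characteristic $p$, and let $F$ be any presheaf of abelian groups, or of spectra, on $Sch(k)$. If $F_{cdh}\ozpi=0$, then $F|_{Sm(k)}\ozpi$ is motivically trivial.
\end{theoNo}

In \cite{FV} presheaves are given on smooth schemes, and are extended to singular schemes by left Kan extension before being sheafified. Write $F^L$ for the homotopy left Kan extension. In this setting we can also keep integer coefficients, and replace the field by a base scheme.

\begin{theoNo}[{Theorem~\ref{theo:base}}]
Let $S$ be a noetherian scheme of finite dimension which has no imperfect residue field of characteristic two. Let $F$ be any presheaf of abelian groups, or bounded below presheaf of spectra, on $Sm(S)$. If $(F^L)_{cdh}=0$, then $F$ is motivically trivial.
\end{theoNo}

For example, $S$ can be $\Spec\ZZ$, any perfect field, or any scheme of finite type over $\ZZ[\frac12]$. The change of hypothesis is forced. The first theorem is false, even rationally, over every imperfect field and over every discrete valuation ring (Example~\ref{exam:false}).

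Both results are deduced from a conservativity theorem. Call an object \emph{birationally trivial} if it becomes zero once dense open immersions are inverted as well.

\begin{theoNo}[{Theorem~\ref{theo:cons}}]
Let $k$ be a field which is perfect or of characteristic different from two. If $F\in\SHs(k)$ is bounded below, birationally trivial, and zero in $\SH(k)$, then $F=0$.
\end{theoNo}

The closest earlier work is the following. Under resolution of singularities, Voevodsky compared the Nisnevich and cdh homotopy categories of a field without using transfers \cite{Voe10b}. His argument dominates blow-ups by blow-ups with smooth centres, and does not apply to imperfect fields. After $\PP^1$-stabilisation, the conclusion of the second theorem follows from Cisinski's cdh descent theorem \cite{Cis13}. The work lies in removing the stabilisation, for which there is no cancellation theorem in the absence of transfers. Bachmann and Yakerson proposed that stabilisation is conservative on bounded below $\Gm$-suspensions \cite{BY}. Over perfect fields, Bachmann \cite{Bac} proved conservativity for threefold suspensions in positive characteristic, and for single suspensions in characteristic zero; see also \cite{Lev10,Fel}. The third theorem gives single suspensions over every perfect field.

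We do not prove the first theorem with integer coefficients. The proof gives that statement as soon as valuation rings over $k$ are filtered colimits of smooth algebras (Remark~\ref{rema:LU}). Resolution statements over perfect fields have recently been put forward in a formalisation project, and are taken as hypotheses in \cite{CMI}. We have not examined them and we do not use them. We also leave open the case of imperfect fields of characteristic two in the last two theorems.

\subsection{Outline}

We prove separately that $F$ is birationally trivial and that it is $\PP^1$-stably trivial, and then apply the third theorem.

Section~\ref{sec:bir} treats birational triviality, which holds integrally over any field. The only valuations involved are monomial ones, so toric subdivisions take the place of resolution. The argument draws on Bloch's subdivisions \cite{Blo}, Levine's description of the zero slice \cite{Lev08}, and Suslin's rational contractions \cite{Sus03}.

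Section~\ref{sec:cons} proves the conservativity theorem. We freely add transfers along finite syntomic morphisms and filter the result by the degree of the morphism. The graded pieces are supported in high codimension, so an object which is killed by adding transfers must be more highly connected than it was assumed to be. The models for this are the proofs of the zero slice conjecture by symmetric powers \cite{Voe04} and by Hilbert schemes \cite{BE}. Our estimates are low degree relatives of the Freudenthal theorems of \cite{Bac,ABH}.

In Section~\ref{sec:app} we put these together. Stable triviality in the first theorem comes from Temkin's inseparable local uniformisation \cite{Tem} and the invariance of $\SH\ozpi$ under perfection \cite{EK}.

\subsection{Notation and conventions}

$Sch(S)$ is the category of separated $S$-schemes of finite type, and $Sm(S)$ is the subcategory of smooth ones. Colimits are homotopy colimits. Abelian groups are regarded as Eilenberg--Mac Lane spectra. We omit $\Sigma^\infty_{S^1}$, point $\Gm$ at $1$, and put $T=\A^1/(\A^1-0)$. A presheaf is evaluated on a filtered colimit of rings by taking the colimit of its values. An object is \emph{$c$-connective} if its homotopy sheaves vanish in degrees $<c$.

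We use the following facts.
\begin{enumerate}
\item[(F1)] Over any field, motivic localisation preserves connectivity, and the homotopy sheaves of an object of $\SHs(k)$ are strictly $\A^1$-invariant \cite{Mor05}.
\item[(F2)] If $G$ is strictly $\A^1$-invariant and $x$ is a point of codimension $i$ of a smooth variety $X$, then $H^j_x(X,G)=0$ for $j\neq i$. The Cousin complex with terms $\bigoplus_{x\in X^{(i)}}H^i_x(X,G)$ computes $H^*_{Nis}(X,G)$ \cite{CTHK}.
\item[(F3)] A presheaf of spectra on $Sch(S)$, with $S$ noetherian of finite dimension, has zero cdh sheafification if and only if it vanishes on all henselian valuation rings over $S$ \cite{GK,Voe10b}.
\end{enumerate}
For finite fields, (F1) and (F2) use \cite{HK}. Together they imply that $X/(X-C)$ is $c$-connective if $C\subset X$ is closed of codimension $\geq c$.

\section{Valuation rings and birational sheaves}\label{sec:bir}

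\subsection{Statement and strategy}

In this section we work with Nisnevich sheaves of spectra, without imposing $\A^1$-invariance. Let $L$ be the localisation at the projections $\A^1_X\to X$ and the dense open immersions. A \emph{birational equivalence} is a morphism inverted by $L$. Our goal is the following.

\begin{prop}\label{prop:bir}
Let $k$ be any field and $F$ a presheaf of spectra on $Sm(k)$. Suppose that $F$ vanishes on every henselian valuation ring which is a filtered colimit of smooth $k$-algebras. Then $LF=0$.
\end{prop}

We introduce a class of test objects, and show that a map from a test object to $F$, or to a birationally trivial sheaf, can be killed by a birational equivalence from another test object.

\subsection{Toric cells}

Fix an infinite field $K$.

\begin{defi}
A \emph{cell} is an open subscheme $O$ of a smooth complete toric $K$-variety $X_\Sigma$ which contains all the fixed points of the torus. For a cone $\sigma\in\Sigma$, let $O_\sigma$ be the intersection of $O$ with the orbit closure $V(\sigma)$. Let $\partial O$ be the union of the subsheaves $O_\sigma\subset O$ for $\sigma\ne0$, and put $P(O)=O/\partial O$. A \emph{refinement} is a morphism of cells $O'\to O$ induced by a subdivision of $\Sigma$.
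\end{defi}

Each $O_\sigma$ is a cell for a quotient torus, and the refinements of $O$ form a cofiltered system. The sheaf $\partial O$ is the homotopy colimit of the $O_\sigma$ over the poset of nonzero cones. Indeed, among the orbit closures containing the image of a connected smooth scheme there is a smallest one.

\begin{lemm}\label{lemm:refine}
A refinement induces a birational equivalence $P(O')\to P(O)$.
\end{lemm}

\begin{proof}
Each $O_\sigma$ is smooth and rational, so $O_\sigma\to\Spec K$ is a birational equivalence. Hence $L$ identifies $\partial O$ with the nerve of the poset of nonzero cones. The map of nerves sends a cone to the smallest cone of $\Sigma$ containing it. This is the carrier map of a subdivision of a sphere, so it is a homotopy equivalence.
\end{proof}

\begin{lemm}\label{lemm:kill}
Let $O$ be a cell and $N$ a sheaf of spectra on the category of smooth $K$-schemes over $O$. Suppose that $N(V)=0$ whenever $V$ is a henselian valuation ring over $O$, ind-smooth over $K$, whose closed point maps to the generic point of an orbit. Then $\colim_{O'}\map(P(O'),N)=0$, where $O'$ runs over the refinements of $O$.
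\end{lemm}

\begin{proof}
\emph{The colimit of the $N(O')$ is zero.} Let $f$ be a nonzero Laurent polynomial. If $\Sigma'$ refines the normal fan of its Newton polytope, the closure of its zero locus in the torus contains no fixed point of $X_{\Sigma'}$, and may be removed. On the resulting cell, $f$ is locally a unit times one of its monomials. We can also arrange that, locally, one of two given monomials divides the other.

Take a compatible system of points $x'\in O'$ and put $V=\colim\OO_{O',x'}$. By the above, $V$ is a valuation ring, and it is ind-smooth. If $x'$ lies in the orbit of a cone $\sigma'$, the monomials in $\sigma'^\perp$ are units at $x'$. So every nonzero Laurent polynomial in these monomials is a unit of $V$, and $x'$ is the generic point of its orbit. The same holds for the localisations of $V$. The henselian local rings of \'etale $V$-schemes are therefore among the rings on which $N$ vanishes.

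Zariski cohomology commutes with cofiltered limits of spectral spaces. Applying this to the derived direct images from the Nisnevich to the Zariski sites, we get $\colim H^j_{Nis}(O',\pi_iN)=0$ for all $i,j$. These groups vanish for $j>\dim O$, so the descent spectral sequences give the claim.

\emph{The boundary.} The spectrum $\map(\partial O',N)$ is the totalisation of the cosimplicial spectrum
\[ [m]\longmapsto\prod_{0\neq\sigma_0\subseteq\dots\subseteq\sigma_m}N(O'_{\sigma_m}), \]
which is functorial for refinements. Strict chains have bounded length, so the totalisation commutes with our filtered colimit. Thus it suffices to prove the following, for $O$ and hence for each of its refinements. Given $c\in\pi_jN(O_\sigma)$, there is a refinement $O'$ such that $c$ vanishes on every $O'_{\sigma'}$ which dominates $O_\sigma$.

By the first step, $c$ vanishes on some refinement $O^\sharp\subset X_{\Sigma^\sharp}$ of the cell $O_\sigma$. The cones of $\Sigma^\sharp$ are defined by finitely many linear forms in $\sigma^\perp$. Choose a smooth subdivision $\Sigma'$ of $\Sigma$ on whose cones each of these forms has constant sign. Then every dominant $V(\sigma')\to V(\sigma)$ factors through a toric morphism $V(\sigma')\to X_{\Sigma^\sharp}$, which takes fixed points to fixed points. Remove from the preimage of $O$ in $X_{\Sigma'}$ the finitely many preimages of $X_{\Sigma^\sharp}-O^\sharp$. What remains is the required cell.
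\end{proof}

\subsection{Effaceable sheaves}

\begin{defi}
A sheaf of spectra $E$ on $Sm(K)$ is \emph{effaceable} if, for every cell $O$ and every morphism $a:P(O)[j]\to E$, there are a cell $O'$ and a birational equivalence $\pi:P(O')[j']\to P(O)[j]$ with $a\pi=0$.
\end{defi}

The $P(O)$ are compact and birational equivalences compose. So effaceable sheaves are closed under shifts, extensions and sums, and form a localising subcategory.

\begin{lemm}\label{lemm:line}
Let $Y$ be smooth over $K$ and let $Y'\subset\A^1_Y$ be an open subscheme containing the zero section. Then $Y'/Y$ is effaceable.
\end{lemm}

\begin{proof}
Let $e:Y'\to Y'$ be the retraction onto the zero section, so that $Y'/Y$ is the summand of $Y'_+$ killed by $e$. Given $a:P(O)\to Y'_+$, we will kill $a-ea$. We suppress the shift, which plays no role.

Let $\Y\subset Y'\times O$ be the subsheaf of those morphisms whose image consists of points that are closed in their fibre over $O$. It has the same sections as $Y'\times O$ on schemes \'etale over some $O_\sigma$. Since $P(O)$ is a finite colimit of the $O_\sigma$, the morphism $a$ lifts to a morphism $a':P(O)\to\Y_+$ of sheaves over $O$.

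Identify $(\A^1;0,1)$ with the cell $\square=(\PP^1-\{1\};0,\infty)$, and let $\lambda$ be the coordinate of $\A^1$. Let $\Y^\circ\subset\Y\times\square$ be defined by the open condition $\lambda y\in Y'$. It contains $\Y\times\partial\square$, and $(y,\lambda)\mapsto\lambda y$ is a morphism $h:\Y^\circ\to Y'$ which restricts to $ey$ and $y$ at the two ends.

The sheaf $N=(\Y\times\square)/\Y^\circ$ over the cell $O\times\square$ satisfies the hypothesis of Lemma~\ref{lemm:kill}. To see this, take a section $y$ of $\Y$ on a local scheme whose closed point maps to the generic point of an orbit of $O\times\square$. At that point $\lambda$ is $0$, or $1$, or transcendental over the residue field of the image in $O$. In the last case it is also transcendental over the residue field of $y$, so $\lambda y$ is zero or generic in its fibre. In all cases $\lambda y\in Y'$.

Consider
\[ a'\wedge\id:\ P(O\times\square)=P(O)\wedge(\square/\partial\square)\longrightarrow(\Y\times\square)/(\Y\times\partial\square). \]
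By Lemma~\ref{lemm:kill}, its restriction to some refinement $O'$ of $O\times\square$ lifts to $\Y^\circ/(\Y\times\partial\square)$. Because $h$ is defined on $\Y^\circ$, the composite
\[ \Y^\circ/(\Y\times\partial\square)\longrightarrow(\Y\times\partial\square)_+[1]\stackrel{h}{\longrightarrow}Y'_+[1] \]
is zero. The two components of the boundary $\square/\partial\square\to\partial\square_+[1]$ are opposite, and each is an $\A^1$-equivalence. Let $\pi:P(O')\to P(O\times\square)\to P(O)[1]$ be induced by the component at $\lambda=1$. Then $(a-ea)[1]\circ\pi=0$, and $\pi$ is a birational equivalence by Lemma~\ref{lemm:refine}.
\end{proof}

\begin{lemm}\label{lemm:kernel}
Every birationally trivial sheaf on $Sm(K)$ is effaceable.
\end{lemm}

\begin{proof}
These sheaves are generated by the $\A^1_Y/Y$, to which Lemma~\ref{lemm:line} applies, and by the $X/(X-C)$ with $C$ nowhere dense. By Gabber's presentation theorem \cite[Theorem 3.1.1]{CTHK}, every point of $C$ has arbitrarily small neighbourhoods $X'$ such that $X'/(X'-C)\cong\A^1_Y/(\A^1_Y-C')$, with $C'$ finite over a smooth scheme $Y$. As $K$ is infinite, after shrinking $Y$ and translating we can assume that $C'$ misses the zero section. Lemma~\ref{lemm:line}, applied to $\A^1_Y$ and to $\A^1_Y-C'$, shows that $X'/(X'-C)$ is effaceable. These open sets and those which miss $C$ form a basis of $X$. A hypercover by members of this basis presents $X/(X-C)$ as a colimit of effaceable sheaves.
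\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bir}]
We can assume that $F$ is a Nisnevich sheaf. Let $K$ be the function field of a smooth $k$-variety of positive dimension. Restriction to $Sm(K)$ preserves both birationally trivial and $L$-local sheaves. The sheaf $F_K$ is effaceable by Lemmas~\ref{lemm:refine} and~\ref{lemm:kill}, and the fibre of $F_K\to(LF)_K$ is effaceable by Lemma~\ref{lemm:kernel}. So $(LF)_K$ is effaceable. As it is also local, every morphism to it from a shift of the cell $\Spec K$ is zero. Thus $(LF)(K)=0$. For connected $X$ we have $(LF)(X)=(LF)(k(X)(t))$, so $LF=0$.
\end{proof}

\section{Syntomic transfers and codimension of support}\label{sec:cons}

In this section $k$ is a field and we work in $\SHs(k)$. The goal is Theorem~\ref{theo:cons}.

\subsection{Preliminaries}

\begin{defi}
Let $\T_c\subset\SHs(k)$ be the subcategory generated under colimits and extensions by the objects $(X/(X-C))[-c]$, where $X$ is smooth and $C$ is closed of codimension $\geq c$.
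\end{defi}

Its objects are connective, and it suffices to take $X$ affine.

\begin{lemm}\label{lemm:T1}
A connective birationally trivial object $F$ lies in $\T_1$.
\end{lemm}

\begin{proof}
The subcategory $\T_1$ is the connective part of a $t$-structure. So there is a triangle $F'\to F\to F''$ with $F'\in\T_1$ and $\pi_j\map(X/(X-C),F'')=0$ for $j\geq-1$ and $C$ nowhere dense. The object $F''$ is connective and birationally trivial. At a point $x$ of codimension one, (F2) identifies $H^1_x(X,\pi_mF'')$ with $\pi_{m-1}$ of the local cohomology spectrum of $F''$ at $x$. This vanishes for all $m\geq0$. Hence each $\pi_mF''$ is equal to the first term of its Cousin complex, and has no higher cohomology. Therefore $F''$ inverts dense open immersions. Being birationally trivial, it is zero.
\end{proof}

We use two categories of correspondences from \cite[\S4]{EHKSY3}. In the first, a morphism from $U$ to $X$ is a span $U\leftarrow Z\to X$ with $Z\to U$ finite syntomic. In the second, the span is \emph{oriented}, that is, equipped with a trivialisation of $\omega_{Z/U}$. In either case there is a symmetric monoidal functor $\gamma^*$ which adds transfers. Its right adjoint $\gamma_*$ is conservative, preserves colimits, and commutes with Nisnevich and motivic localisation (loc.\ cit.\ and \cite[\S3.2]{EHKSY1}).

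Write $\Theta=\gamma_*\gamma^*$, and $\Theta^{un}$ or $\Theta^{or}$ when we need to distinguish the unoriented and oriented cases. If $\M(X)$ is the sheaf of groupoids of spans to $X$, with its disjoint union, then $\Theta(X_+)$ is the motivic localisation of the group completion of $\M(X)$.

An additive presheaf $H$ of abelian groups with either kind of transfers has framed transfers. If it is homotopy invariant, it has the following two properties.
\begin{enumerate}
\item[(F4)] $H_{Nis}$ is strictly $\A^1$-invariant. For perfect $k$ see \cite{GP} and \cite[Theorem 3.4.11]{EHKSY1}. For arbitrary $k$ this is Druzhinin's theorem \cite{Dru}.
\item[(F5)] For an infinite function field $K$, the map $H(\mathbb{G}_{m,K})\to H(K(t))$ is injective \cite{GP}.
\end{enumerate}
Over a perfect field, the next lemma follows from the cancellation theorem of \cite{EHKSY1}. We give the part of Voevodsky's argument \cite{Voe10a} that is needed in general.

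\begin{lemm}\label{lemm:cancel}
If $F\in\SHs(k)$ is bounded below and zero in $\SH(k)$, then $\Theta F=0$.
\end{lemm}

\begin{proof}
The object $E=\gamma^*F$ is bounded below, and its $\Gm$-stabilisation is zero. After a shift, it suffices to show that $H_0=\pi_0E$ vanishes if $E$ is connective. Let $H_{n+1}$ be the largest homotopy invariant quotient of $H_n\otimes(\Gm,1)$, formed in presheaves with transfers.

We claim that for $U$ affine the map $H_n(U)\to H_{n+1}(U\times\Gm)$, $h\mapsto h\otimes(\id-1)$, is injective. Consider a span $U'\times\Gm\leftarrow Z\to X\times\Gm$ with $U'$ affine, and let $t,x$ be the two coordinates on $\Gm$. Since $x$ and $x^{-1}$ are integral over $\OO(U')[t^{\pm1}]$, the subscheme $\{t^N=x\}\subset Z$ is finite over $U'$ for large $N$. It is then syntomic, and $dt$ and the equation $t^N-x$ orient it if $Z$ is oriented. This operation commutes with sums, with change of $U'$, and with composition in $X$.

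A relation $h\otimes(\id-1)=0$ is witnessed by finitely many spans over $U$ and $U\times\A^1$. Apply the operation to them with a common $N$. As $H_n$ is homotopy invariant, we find that $h$ is killed by the difference of the subschemes $\{t^N=t\}$ and $\{t^N=1\}$ of $\Gm$. The corresponding subschemes of $\A^1$ are homotopic, by linear interpolation of their equations. So the difference is, up to sign, the origin with some orientation. This acts invertibly, which proves the claim.

By (F4) there are compatible morphisms $E\wedge\Gm^{\wedge n}\to(H_n)_{Nis}$. By the claim, (F5) and (F2), the maps $H_0(U)\to(H_n)_{Nis}(U\times\Gm^n)$ are injective. But every element of a generic stalk of $H_0$ dies in some $E\wedge\Gm^{\wedge n}$. So $H_0=0$.
\end{proof}

\subsection{The filtration by degree}

Let $X$ be smooth and affine, and let $\M_d(X)\subset\M(X)$ consist of the spans of degree $d$. Finite syntomic algebras have unobstructed deformations, and Weil restrictions of $X$ are smooth. So $\M_d(X)=[A/GL_d]$, where $A$ is the smooth scheme which parametrises spans with a basis of $\OO_Z$. As a Nisnevich sheaf it is the colimit of the smooth schemes $A\times GL_d^n$. In particular, codimension estimates and homotopy purity can be applied to it term by term.

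Let $\Fil_d(X_+)$ be the group completion of the submonoid of spans which are, Nisnevich locally, disjoint unions of spans of degree $\leq d$. Over a henselian local scheme, $\M(X)$ is the free symmetric monoidal groupoid on the connected spans. By the Barratt--Priddy--Quillen theorem, the stalk of $\Fil_d(X_+)$ is the suspension spectrum of the groupoid of connected spans of degree $\le d$.

A connected span over a henselian local scheme is henselian local, so $\Fil_d$ takes Nisnevich squares to pushouts. It also preserves $\A^1$-homotopies. It therefore extends to a colimit preserving endofunctor of $\SHs(k)$, and $\Theta=\colim\Fil_d$. We have
\[ \Fil_1^{un}F=F,\qquad \Fil_1^{or}F=F\wedge(\Gm)_+ . \]
Let $\M_d^{dec}(X)\subset\M_d(X)$ be the subsheaf of spans which are locally a disjoint union of two nonempty spans. The description of the stalks gives $\gr_d(X_+)=\M_d(X)/\M_d^{dec}(X)$. Hence
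\begin{equation}\label{equa:gr}
\gr_d\bigl(X/(X-C)\bigr)=\M_d(X)/R,\qquad R=\M_d^{dec}(X)\cup\M_d(X-C).
\end{equation}
The subsheaf $R$ is the image of a representable \'etale morphism, because the idempotents of a finite flat algebra form an \'etale scheme.

\begin{lemm}\label{lemm:sieve}
Let $V$ be smooth and $W\subset V$ closed of codimension $\geq c$. Let $R\subset V$ be the sheaf image of an \'etale morphism, and suppose that $R\supset V-W$. Then $V/R\in\T_c[c]$. The same holds for the stacks $V=\M_d(X)$.
\end{lemm}

\begin{proof}
Let $V'_\bullet$ be the \v{C}ech nerve of the \'etale morphism. Then $V/R$ is the cofibre of $\colim V'_n/(V'_n-W)\to V/(V-W)$. For the stacks, apply this to each $A\times GL_d^n$.
\end{proof}

\begin{lemm}\label{lemm:gr}
If $C$ has codimension $\geq c$ in $X$ and $d\geq2$, then $\gr_d(X/(X-C))\in\T_e[e]$, where
\[ e=\min(2c,c+1)\ \text{ if } d=2,\qquad e=\min(2c,c+2)\ \text{ if } d\geq3 . \]
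\end{lemm}

\begin{proof}
Let $C_d\subset\M_d(X)$ be the closed locus where $Z$ maps set-theoretically into $C$. Over a henselian local scheme outside $C_d$, a span is either disconnected or maps into $X-C$. By (\ref{equa:gr}) and Lemma~\ref{lemm:sieve}, it suffices to show that $\codim C_d\geq e$.

If $Z$ is a finite scheme with $r$ points over an algebraically closed field, the evaluation map $\underline{\hom}(Z,X)\to X^r$ is smooth. So the fibre of $C_d$ over $Z$ has codimension $\geq rc$. It remains to show that, in the smooth stack of finite syntomic schemes of degree $d$, the locus $r=1$ has codimension $\geq1$ for $d=2$ and $\geq2$ for $d\geq3$.

Write such a $Z$ as a connected component of $\{f_1=\dots=f_m=0\}\subset\A^m$. Let $B$ be the affine space of $m$-tuples of polynomials of degree at most $N$, with $N\geq2$ large enough that $f\in B$. Over an \'etale neighbourhood of $f$, the scheme $Z$ extends to a finite open and closed part of the universal zero scheme. Pulling back along a morphism to a smooth stack does not increase codimension, so it suffices to prove the bounds in this family.

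The universal zero scheme $I\subset B\times\A^m$ has dimension $\dim B$. The map $(f,x)\mapsto(x,df(x))$ makes it a vector bundle over $\A^m\times\mathrm{Mat}_m$. The points of multiplicity $\geq2$ therefore form an irreducible hypersurface, defined by the determinant. Those of multiplicity $\geq3$ form a closed subset of it, which is proper because of the example $(x_1^2,x_2,\dots,x_m)$. The images of these two loci in $B$ have codimension $\geq1$ and $\geq2$.
\end{proof}

\subsection{Covers of degree two}

For $c\geq2$, Lemma~\ref{lemm:gr} shows that the lowest homotopy sheaf is affected only by $\Fil_2$. We now study this step.

\begin{lemm}\label{lemm:or}
For every connective $E$, the cofibre of $T^{\wedge2}\wedge E\to\Theta^{or}(T^{\wedge2}\wedge E)$ is $4$-connective.
\end{lemm}

\begin{proof}
We can assume that $E=X_+$ with $X$ affine. Put $Y=T^{\wedge2}\wedge X_+$, which is the quotient associated with $0\times X\subset\A^2\times X$. By Lemma~\ref{lemm:gr}, $\gr_dY$ is $4$-connective for $d\geq3$. Moreover, $\Fil_2Y/Y$ is the fibre of the boundary morphism
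\[ \beta:\gr_2Y\longrightarrow(\Fil_1Y/Y)[1]=Y\wedge\Gm[1]. \]
It suffices to construct a morphism $s:T^{\wedge3}\wedge X_+\to\gr_2Y$ with $4$-connective cofibre such that $\beta s$ is invertible, since the fibre of $\beta$ is then the cofibre of $s$.

Write $\M=\M_2^{or}(\A^2\times X)$. On $B=\A^3\times X$, with coordinates $(a,b,y,x)$, consider the span
\[ Z=\{z^2-az+b=0\}\longrightarrow\A^2\times X,\qquad z\longmapsto(z,y,x), \]
oriented by its equation. Let $B^1\subset B^\circ\subset B$ be the open sets $(b,y)\neq0$ and $(a,b,y)\neq0$. Over $B^1$ the span misses $0\times X$, and along $B^\circ-B^1$ it is locally disconnected. So it defines $s:B/B^\circ\to\M/R=\gr_2Y$.

\emph{The cofibre of $s$.} Suppose that a scheme $Z$ of degree two over a field maps set-theoretically to $0\in\A^2$. Then $Z\to\A^2$ is either the zero map or a closed immersion. The first condition defines a closed substack of $\M$ of codimension four. By Lemma~\ref{lemm:sieve}, removing it changes $\M/R$ by a $4$-connective cofibre.

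By excision, we can thus replace $\M/R$ with $\M'/(\M'-W)$. Here $\M'\subset\M$ is the open subscheme where $Z\to\A^2$ is a closed immersion. It is smooth over $\mathrm{Hilb}^2(\A^2)$, and $W$ is the preimage of the line $\PP^1\subset\mathrm{Hilb}^2(\A^2)$ of subschemes supported at the origin. In the chart of ideals $(z_1^2-az_1+b,\ z_2-y-wz_1)$, this line is given by $a=b=y=0$. So $W$ is smooth of codimension three, and $B$ meets it transversally in $0\times X$.

Over $W$ we have $\OO_Z=\OO\oplus\mathcal{L}$, where $\mathcal{L}=\OO(1)$ has square zero. An orientation consists of a trivialisation of $\mathcal{L}$ and a scalar. A morphism $Z\to X$ consists of a point and a tangent vector. Hence $W$ is a vector bundle over $(\A^2-0)\times X$. Its normal bundle is pulled back from $\PP^1$, where it is a sum of line bundles, so it is trivial. By homotopy purity, the cofibre of $B/B^\circ\to\M'/(\M'-W)$ is $T^{\wedge3}\wedge(\A^2-0)\wedge X_+$. This is $4$-connective.

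\emph{The composite $\beta s$.} The span gives a morphism of triangles from $B^\circ/B^1\to B/B^1\to B/B^\circ$ to $\Fil_1Y\to\Fil_2Y\to\gr_2Y$. Use the normal coordinates $(b,y)$ and the coordinate $a$ to write $B^\circ/B^1=Y\wedge(\Gm)_+$. Then $(B/B^\circ)[-1]$ is the summand $Y\wedge\Gm$.

To compute $B^\circ/B^1\to\Fil_1Y$, pass to the \'etale neighbourhood of $B^\circ-B^1$ given by $b=z(a-z)$, $z\neq a$, $2z\neq a$. There $Z$ is the disjoint union of the sections $z$ and $a-z$. The second misses $0\times X$ and contributes zero. The first has orientation $2z-a$. Along $z=y=0$ this unit is $-a$, and the normal coordinates $b$ and $z$ differ by the factor $a$.

So the induced map $Y\wedge(\Gm)_+\to Y\wedge\Gm$ comes from the prime field. Under Morel's computation \cite{Mor12}, it is given by the element
\[ \langle a\rangle[-a]=[-a]=[-1]+\langle-1\rangle[a]\ \in\ K_1^{MW}(\Gm), \]
where we have used $[a][-a]=0$. Its restriction to the summand $Y\wedge\Gm$ is the unit $\langle-1\rangle$.
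\end{proof}

The last lemma is needed only for imperfect fields, where closed subsets need not be generically smooth.

\begin{lemm}\label{lemm:un}
Suppose that $\mathrm{char}\,k\neq2$ and $F\in\T_2$. Then $\pi_1\gr_2^{un}F$ is a quotient of $\pi_0(F\wedge\Gm)$.
\end{lemm}

\begin{proof}
Let $\M_2^{et}(X)\subset\M_2(X)$ be the open substack where $Z$ is \'etale. It contains $\M_2^{dec}(X)$. This gives a triangle of colimit preserving functors $\gr_2^{et}\to\gr_2^{un}\to Q$, where $Q(X_+)=\M_2(X)/\M_2^{et}(X)$. On the \'etale locus we have $r=2$ in the proof of Lemma~\ref{lemm:gr}. So $\gr_2^{et}F$ is $2$-connective, and $\pi_1\gr_2^{un}F=\pi_1QF$.

As $2$ is invertible, $\M_2(\Spec k)=[\A^1/\Gm]$, with universal cover $z^2=\delta$. The non-\'etale locus is $\delta=0$. Over it, the Weil restriction of $X$ is the tangent bundle of $X$. By homotopy purity, $Q(X_+)$ is the colimit of a simplicial object with terms $T\wedge(\Gm^n)_+\wedge X_+$, functorially in $X$. The same formula then holds for $F$, so $\pi_1(T\wedge F)\to\pi_1QF$ is surjective.
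\end{proof}

\subsection{Conservativity}

\begin{theo}\label{theo:cons}
Let $k$ be a field which is perfect or of characteristic different from two. If $F\in\SHs(k)$ is bounded below, birationally trivial, and zero in $\SH(k)$, then $F=0$.
\end{theo}

\begin{proof}
The hypotheses are invariant under shifts. So it suffices to show that $\pi_0F=0$ if $F$ is connective.

By Lemma~\ref{lemm:T1}, $F\in\T_1$. By Lemma~\ref{lemm:gr} with $c=1$, the cofibre of $F\to\Theta^{un}F$ lies in $\T_2[1]$. By Lemma~\ref{lemm:cancel}, this cofibre is $F[1]$. Therefore $F\in\T_2$.

\emph{The case where $k$ is perfect.} Stratify $C$ by smooth subschemes with trivial normal bundle. Homotopy purity shows that $\T_2$ is generated under colimits and extensions by objects $\Gm^{\wedge2}\wedge E$ with $E$ connective. By Lemma~\ref{lemm:or}, the cofibre of $F\to\Theta^{or}F$ is $2$-connective. Since $\Theta^{or}F=0$, we get $\pi_0F=0$.

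\emph{The case where $\mathrm{char}\,k\neq2$.} Lemma~\ref{lemm:cancel} gives $\Theta^{or}(T^{\wedge2}\wedge F)=0$. By Lemma~\ref{lemm:or}, $T^{\wedge2}\wedge F$ is $3$-connective, that is,
\[ \pi_0(F\wedge\Gm^{\wedge2})=0. \]
On the other hand, Lemma~\ref{lemm:gr} with $c=2$ shows that $\gr_d^{un}F$ is $2$-connective for $d\geq3$. As $\Theta^{un}F=0$, it follows that $\pi_0\Fil_2^{un}F=0$, so $\pi_1\gr_2^{un}F\to\pi_0F$ is surjective. By Lemma~\ref{lemm:un}, $\pi_0F$ is a quotient of $\pi_0(F\wedge\Gm)$. The functor $\pi_0(-\wedge\Gm)$ is right exact on strictly $\A^1$-invariant sheaves. Applying it, we see that $\pi_0(F\wedge\Gm)$ is in turn a quotient of $\pi_0(F\wedge\Gm^{\wedge2})=0$.
\end{proof}

\section{Motivic applications}\label{sec:app}

\subsection{The vanishing theorems}

For $E\in\SH(k)$, let $\underline{E}$ be the presheaf on $Sch(k)$ which sends $f:Y\to\Spec k$ to $\map_{\SH(Y)}(1,f^*E)$. It satisfies cdh descent \cite[3.7]{Cis13}. For a presheaf $F$ on $Sm(k)$, adjunction gives
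\begin{equation}\label{equa:adj}
\map_{\SH(k)}(\Sigma^\infty_{\Gm}F,E)=\map(F^L,\underline{E}).
\end{equation}

\begin{theo}\label{theo:base}
Let $S$ be a noetherian scheme of finite dimension which has no imperfect residue field of characteristic two. Let $F$ be a bounded below presheaf of spectra on $Sm(S)$. If $(F^L)_{cdh}=0$, then $F$ is motivically trivial.
\end{theo}

\begin{proof}
The pullback functors $\SHs(S)\to\SHs(k(s))$, for $s\in S$, are jointly conservative. This follows from the Morel--Voevodsky localisation theorem and continuity, by induction on the dimension (see the proof of \cite[Corollary 14]{Hoy}).

The pullback of $F$ to $s$ is represented by the bounded below presheaf $F_s=F^L|_{Sm(k(s))}$. We have $(F_s)^L=F^L$ on $k(s)$-schemes, as one checks on representable presheaves. By (F3), $(F_s)^L$ vanishes on all henselian valuation rings over $k(s)$. So $F_s$ is birationally trivial by Proposition~\ref{prop:bir}, and it is zero in $\SH(k(s))$ by (\ref{equa:adj}) and (F3). Now apply Theorem~\ref{theo:cons}.
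\end{proof}

\begin{theo}[{cf. \cite[Theorem 5.3.1]{Kel}}]\label{theo:field}
Let $k$ be a perfect field of exponential characteristic $p$, and let $F$ be a presheaf of spectra on $Sch(k)$. If $F_{cdh}\ozpi=0$, then $F|_{Sm(k)}\ozpi$ is motivically trivial.
\end{theo}

\begin{proof}
By (F3) the hypothesis passes to the truncations $\tau_{\geq-m}F$, whose colimit is $F$. So we can assume that $F$ is bounded below. Put $F'=F|_{Sm(k)}\ozpi$. It is birationally trivial by Proposition~\ref{prop:bir}. By Theorem~\ref{theo:cons} and (\ref{equa:adj}), it suffices to show that every morphism $F'^L\to\underline{E}$ is zero when $E\in\SH(k)$ is $\ZZ\ozpi$-linear.

For $Y\in Sch(k)$, the perfection $Y_{perf}$ is the limit of a functorial tower of finite universal homeomorphisms in $Sch(k)$. If $p=1$ we put $Y_{perf}=Y$. For a presheaf $N$ on $Sch(k)$, define $N^{perf}(Y)=N(Y_{perf})$. Universal homeomorphisms induce equivalences on $\SH(-)\ozpi$ \cite{EK}, so $\underline{E}\to\underline{E}^{perf}$ is invertible. Every morphism $F'^L\to\underline{E}$ therefore factors through $(F'^L)^{perf}$.

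The value of this presheaf on a henselian valuation ring $V$ is $F'^L(V_{perf})$. A perfect valuation ring over $k$ is a filtered colimit of smooth $k$-algebras, by inseparable local uniformisation (\cite[Theorem 1.3.2]{Tem}; see also \cite{AD}). In characteristic zero, the same holds for every valuation ring. Hence
\[ F'^L(V_{perf})=F(V_{perf})\ozpi=0. \]
So $(F'^L)^{perf}$ has zero cdh sheafification, and has no nonzero morphism to $\underline{E}$.
\end{proof}

\begin{rema}\label{rema:LU}
If every henselian valuation ring over $k$ is a filtered colimit of smooth algebras, then $(F|_{Sm(k)})^L\to F$ is a cdh-local equivalence. In that case Theorem~\ref{theo:base} gives Theorem~\ref{theo:field} with integer coefficients. No principalisation of ideals is needed.
\end{rema}

\subsection{Nisnevich and cdh homotopy categories --- After Voevodsky}

Let $\SHs_{cdh}(k)$ be the category of $\A^1$-invariant cdh sheaves of spectra on $Sch(k)$.

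\begin{coro}[{cf. \cite{Voe10b}, \cite[Corollary 5.3.9]{Kel}}]
Let $k$ be a perfect field of exponential characteristic $p$. For every presheaf of spectra on $Sch(k)$, the Nisnevich and the cdh motivic localisations agree on smooth schemes after inverting $p$. In particular, the functor $\SHs(k)\ozpi\to\SHs_{cdh}(k)\ozpi$ is fully faithful.
\end{coro}

\begin{proof}
Restriction to $Sm(k)$ preserves colimits, $\A^1$-homotopies and local objects. By Theorem~\ref{theo:field}, after inverting $p$ it takes cdh-local equivalences to motivic equivalences. So it commutes with the localisation functors. The second statement follows because $F^L|_{Sm(k)}=F$.
\end{proof}

\begin{coro}[{cf. \cite[Corollary 5.3.8]{Kel}}]
Let $S$ be as in Theorem~\ref{theo:base}, and let $X_\bullet\to X$ be a cdh hypercover in which $X$ and all the $X_n$ are smooth over $S$. Then $\colim X_{n+}\to X_+$ is an isomorphism in $\SHs(S)$. Consequently, for every strictly $\A^1$-invariant sheaf $G$ on $Sm(S)$ there is a spectral sequence
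\[ E_1^{i,j}=H^j_{Nis}(X_i,G)\Longrightarrow H^{i+j}_{Nis}(X,G). \]
\end{coro}

\begin{proof}
Apply Theorem~\ref{theo:base} to the cofibre. Its left Kan extension is given by the same formula on $Sch(S)$, and vanishes on henselian valuation rings.
\end{proof}

\subsection{Counterexamples over other bases}

We finish by showing that the hypothesis of Theorem~\ref{theo:base} cannot be replaced with that of Theorem~\ref{theo:field}.

\begin{exam}\label{exam:false}
Consider one of the following two situations.
\begin{enumerate}
\item $S=\Spec k$ with $k$ of characteristic $p$ and $a\in k-k^p$. Put $X=\Spec k[s,t]$ and $g=t^p-a$.
\item $S=\Spec R$ with $R$ a discrete valuation ring. Put $X=\Spec R[s]$ and let $g$ be a uniformiser of $R$.
\end{enumerate}
Let $X'\to X$ be the blow-up of the closed point $x=\{s=g=0\}$. Let $F$ be the cokernel of $\ZZ(X')\oplus\ZZ(x)\to\ZZ(X)$ on $Sch(S)$. Then $F_{cdh}=0$.

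The scheme $X'$ is regular, and it is smooth over $S$ except at the point $x'=\{s=v=0\}$ of the chart $g=sv$. No smooth $S$-scheme mapping to $X'$ meets $x'$, because $g$ cannot lie in the square of the maximal ideal at any of its points. In the first case this is because $da\neq0$ in every fibre of the absolute cotangent sheaf. Likewise, no nonempty smooth $S$-scheme maps to $x$.

Put $X''=X'-x'$. It follows that, on smooth schemes, $F$ is locally the cofibre of the injection $\ZZ(X'')\to\ZZ(X)$. The sheaf $\OO^*\otimes\mathbb{Q}$ is strictly $\A^1$-invariant. However $\mathrm{Pic}(X)=0$, while $\mathrm{Pic}(X'')=\mathrm{Pic}(X')=\ZZ$. So $F|_{Sm(S)}\otimes\mathbb{Q}$ is not motivically trivial.
\end{exam}

\begin{thebibliography}{EHKSY2}
\small

\bibitem[ABH]{ABH} A.~Asok, T.~Bachmann, M.~Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, preprint, 2023.

\bibitem[AD]{AD} B.~Antieau, R.~Datta, \emph{Valuation rings are derived splinters}, Math. Z. 299 (2021).

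\bibitem[Bac]{Bac} T.~Bachmann, \emph{The zeroth $\PP^1$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[BE]{BE} T.~Bachmann, E.~Elmanto, \emph{Voevodsky's slice conjectures via Hilbert schemes}, Algebr. Geom. 8 (2021).

\bibitem[Blo]{Blo} S.~Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).

\bibitem[BY]{BY} T.~Bachmann, M.~Yakerson, \emph{Towards conservativity of $\Gm$-stabilization}, Geom. Topol. 24 (2020).

\bibitem[Cis]{Cis13} D.-C.~Cisinski, \emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie}, Ann. of Math. 177 (2013).

\bibitem[CMI]{CMI} \emph{Categorical motivic integration}, arXiv:2612.26371.

\bibitem[CTHK]{CTHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler, B.~Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997).

\bibitem[Dru]{Dru} A.~Druzhinin, \emph{Strict $\A^1$-homotopy invariance theorem with integral coefficients over fields}, preprint, 2021.

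\bibitem[EHKSY1]{EHKSY1} E.~Elmanto, M.~Hoyois, A.~Khan, V.~Sosnilo, M.~Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

\bibitem[EHKSY2]{EHKSY3} E.~Elmanto, M.~Hoyois, A.~Khan, V.~Sosnilo, M.~Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).

\bibitem[EK]{EK} E.~Elmanto, A.~Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem[Fel]{Fel} N.~Feld, \emph{Milnor--Witt homotopy sheaves and Morel generalized transfers}, Adv. Math. 393 (2021).

\bibitem[FV]{FV} E.~Friedlander, V.~Voevodsky, \emph{Bivariant cycle cohomology}, in Ann. of Math. Stud. 143 (2000).

\bibitem[GK]{GK} O.~Gabber, S.~Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra 219 (2015).

\bibitem[GP]{GP} G.~Garkusha, I.~Panin, \emph{Homotopy invariant presheaves with framed transfers}, Camb. J. Math. 8 (2020).

\bibitem[HK]{HK} A.~Hogadi, G.~Kulkarni, \emph{Gabber's presentation lemma for finite fields}, J. Reine Angew. Math. 759 (2020).

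\bibitem[Hoy]{Hoy} M.~Hoyois, \emph{The localization theorem for framed motivic spaces}, Compos. Math. 157 (2021).

\bibitem[Kel]{Kel} S.~Kelly, \emph{Triangulated categories of motives in positive characteristic}, thesis, arXiv:1305.5349.

\bibitem[Lev08]{Lev08} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem[Lev10]{Lev10} M.~Levine, \emph{Slices and transfers}, Doc. Math., extra volume for A.~Suslin (2010).

\bibitem[Mor05]{Mor05} F.~Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory 35 (2005).

\bibitem[Mor12]{Mor12} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052 (2012).

\bibitem[Sus]{Sus03} A.~Suslin, \emph{On the Grayson spectral sequence}, Proc. Steklov Inst. Math. 241 (2003).

\bibitem[Tem]{Tem} M.~Temkin, \emph{Inseparable local uniformization}, J. Algebra 373 (2013).

\bibitem[Voe00]{Voe00} V.~Voevodsky, \emph{Triangulated categories of motives over a field}, in Ann. of Math. Stud. 143 (2000).

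\bibitem[Voe04]{Voe04} V.~Voevodsky, \emph{On the zero slice of the sphere spectrum}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[Voe10a]{Voe10a} V.~Voevodsky, \emph{Cancellation theorem}, Doc. Math., extra volume for A.~Suslin (2010).

\bibitem[Voe10b]{Voe10b} V.~Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra 214 (2010).

\end{thebibliography}

\end{document}
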